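\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\infty}
\newcommand{\Dir}{{\rm Dir}}
\newcommand{\Neu}{{\rm Neu}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Thermodynamic limit for ideal anyons]{Thermodynamic limit and Thomas-Fermi theory for ideal anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lewin has turned a regularization of Bindini and De Pascale into a mixed fermionic state with a prescribed density. We adapt this idea to ideal anyons in the plane, with an arbitrary statistics parameter $\alpha$. We prove that the Dirichlet and Neumann ground state energies of $N$ anyons in the unit square differ by $O(N^{3/2})$ and are both asymptotic to $e(\alpha)N^2$. The function $e$ is continuous, and it is log-Lipschitz away from the bosonic points. We deduce that the Levy-Lieb functional and the energy in a trap are given, for large $N$, by Thomas-Fermi theory with the constant $e(\alpha)$.
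\end{abstract}

\maketitle

\section{Extending the Bindini-De Pascale-Lewin construction to anyons}\label{sec:construction}

Consider $N$ identical particles in an open set $\Omega\subset\R^2$, which acquire the phase $e^{i\pi\alpha}$ when two of them are exchanged. These are the ideal anyons of~\cite{LeiMyr,Wil}. They are described by a symmetric function $\Psi$ of $X=(x_1,\dots,x_N)\in\Omega^N$, with the energy
$$q_\alpha(\Psi)=\sum_{j=1}^N\int_{\Omega^N}|D_j^\alpha\Psi|^2,\qquad D_j^\alpha=-i\nabla_j+\alpha A_j,\qquad A_j=\sum_{k\neq j}K(x_j-x_k),$$
where $K(x)=x^\perp/|x|^2=\nabla\arg x$. The model is even and $2$-periodic in $\alpha$, up to a gauge transformation or a complex conjugation. It describes bosons for $\alpha=0$ and fermions for $\alpha=1$.

Let $\cQ_N(\Omega)$ be the space of symmetric $\Psi\in L^2(\Omega^N)$ which are $H^1_{\rm loc}$ away from the collisions $x_j=x_k$ and have a finite energy. On the whole plane, this is the form domain of the usual Friedrichs realization~\cite{LunSol14}. The Neumann energy $E_N^\Neu(\Omega)$ is the infimum of $q_\alpha$ over normalized $\Psi\in\cQ_N(\Omega)$. The Dirichlet energy $E_N^\Dir(\Omega)$ is the infimum over those with compact support in $\Omega^N$. Both are zero for $N=0$. We omit $\Omega$ when it is the unit square.

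A basic question is whether the anyon gas has an equation of state, that is, an energy per unit area $e(\alpha)\rho^2$ which does not depend on the boundary condition. One also wants to know whether a trapped gas obeys the corresponding Thomas-Fermi theory, as has been assumed since~\cite{ChiSen,LiBhaMur}. Lundholm and Solovej~\cite{LunSol13} found a lower bound of the right order when $\alpha$ is a fraction with odd numerator. Their constant is a discontinuous function of $\alpha$, which raised the question of whether the true energy is sensitive to the arithmetic nature of $\alpha$, see~\cite{LarLun,Lun17}. Lundholm and Seiringer~\cite{LunSei} then proved that $E_N^\Neu$ and $E_N^\Dir$ lie between two different multiples of $\alpha N^2$, for every $\alpha\in(0,1]$ and large $N$. Effective theories have been derived for anyons with smeared fluxes when $\alpha$ tends to $0$~\cite{LunRou,CorLunRou} or to $1$~\cite{GirRou} with $N$. For ideal anyons at a fixed non-integer $\alpha$, the existence of a common limit, its continuity in $\alpha$ and the validity of Thomas-Fermi theory have, to our knowledge, all remained open. They are proved in Theorems~\ref{thm:limit}, \ref{thm:continuity} and~\ref{thm:TF} below.

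The difficulty is topological. For bosons and fermions, one can localize each particle separately and discard those which end up near the boundary. A discarded anyon leaves behind a flux tube in the region where the others move, and this flux cannot be gauged away.

Lewin~\cite{Lew} met another topological obstruction when constructing fermionic states of given density. Building on~\cite{BinPas}, he went around it with a mixed state. Each member of the mixture has its particles in disjoint balls, where the statistics plays no role, and the members are normalized so that the density is exactly the desired one. We use this idea in the following form. Let $\chi_s(X)$ be real, symmetric and locally Lipschitz functions, indexed by an auxiliary variable $s$, with $\int\chi_s(X)^2ds=1$. Then the mixed state
\begin{equation}
\Gamma=\int|\chi_s\Psi\rangle\langle\chi_s\Psi|\,ds
\label{eq:mixed}
\end{equation}
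has the same $N$-particle density as $\Psi$. Since $\int\chi_s\nabla_j\chi_s\,ds=0$, we have the pointwise localization formula
\begin{equation}
\int|D_j^\alpha(\chi_s\Psi)|^2ds=|D^\alpha_j\Psi|^2+|\Psi|^2\int|\nabla_j\chi_s|^2ds.
\label{eq:IMS}
\end{equation}
In~\cite{Lew} the variable $s$ lists the centers of the balls. In Section~\ref{sec:limit} it will describe a wall which avoids the particles, and in Section~\ref{sec:continuity} a cloud of vortices which surrounds them.

We write $\rho_\Psi$ for the one-particle density, $\av{F}_\Psi=\int F|\Psi|^2$, $n_\omega(X)$ for the number of particles in $\omega\subset\R^2$, and
$$q_\alpha(\Psi;\omega)=\sum_{j=1}^N\int_{\{x_j\in\omega\}}|D_j^\alpha\Psi|^2$$
for the local energy. The following gauge argument is standard, see for instance~\cite{LunSol13,LunSei}.

\begin{lemma}[Gluing and splitting]\label{lem:gauge}
$(i)$ Let $\omega_k$ be finitely many disjoint, simply connected open sets, and let $\Psi_k\in\cQ_{n_k}(\omega_k)$ be normalized with compact support. There is a normalized state $\bigvee_k\Psi_k$ of $\sum_kn_k$ anyons, with density $\sum_k\rho_{\Psi_k}$ and energy $\sum_kq_\alpha(\Psi_k)$.

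$(ii)$ Let $\omega\subset\Omega$ be bounded, open and simply connected, with $|\partial\omega|=0$, and let $\Psi\in\cQ_N(\Omega)$. Then $q_\alpha(\Psi;\omega)\geq\av{E^\Neu_{n_\omega}(\omega)}_\Psi$. If $f\geq0$ is bounded, Lipschitz, symmetric, and vanishes as soon as a particle is on $\partial\omega$, then
$$q_\alpha(f\Psi;\omega)\geq\av{E^\Dir_{n_\omega}(\omega)}_{f\Psi}.$$
\end{lemma}

\begin{proof}
For $k\neq l$ the set $\omega_k\times\omega_l$ is simply connected, so it carries a smooth branch of $\arg(x-y)$. Multiply $\prod_k\Psi_k$ by $e^{-i\alpha\arg(x-y)}$ for every pair of particles in two different sets, and symmetrize. The terms of the symmetrization have disjoint supports, which gives $(i)$.

For $(ii)$, fix the labels of the particles in $\omega$ and freeze the positions $y$ of the others. Multiplying by the factors $e^{i\alpha\arg(x_j-y)}$ removes their fluxes and leaves, for almost every frozen configuration, a function of $\cQ_{n_\omega}(\omega)$. We apply the variational principle to it and integrate. If we start with $(f-\eta)_+\Psi$, this function has compact support, and we conclude by letting $\eta\to0^+$.
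\end{proof}

For a density $\rho\geq0$ with $\int\rho=N$, we define the mixed-state Levy-Lieb functional as in~\cite{Lieb}. Namely, $T_\alpha(\rho)$ is the lowest average energy $q_\alpha$ of a mixture of normalized states of $\cQ_N(\R^2)$ whose average density is $\rho$. It is a convex function of $\rho$. Lewin's construction carries over as follows.

\begin{theorem}[Anyonic states with a given density]\label{thm:apriori}
Let $\alpha\in\R$, $\int\rho=N$ and $\sqrt\rho\in H^1(\R^2)$. Let $r>0$ be such that $\int_{B(x,r)}\rho\leq1$ for all $x$. Then, for a universal constant $C$,
$$T_\alpha(\rho)\leq\int_{\R^2}|\nabla\sqrt\rho|^2+\frac{CN}{r^2}.$$
In particular, $T_\alpha(\rho)\leq\int|\nabla\sqrt\rho|^2+\pi CN\|\rho\|_{L^\ii}$.
\end{theorem}

\begin{proof}
There is a probability $\bP$ on $(\R^2)^N$ whose marginals add up to $\rho$ and under which all the distances $|y_j-y_k|$ are at least $r$. Results of this type are in~\cite{ColMarStr}, and here is a short argument. The sums of marginals of such probabilities form a convex set, which is narrowly closed by tightness. By the Hahn-Banach theorem, it suffices to find, for $\phi\in C_b(\R^2)$ and $\eta>0$, an $r$-separated configuration with $\sum_k\phi(y_k)\geq\int\phi\rho-N\eta$. Choose successively $y_k$ which maximizes $\phi$ up to $\eta$ outside of $\bigcup_{j<k}B(y_j,r)$. This union has mass at most $k-1$. Hence the decreasing rearrangement of $\phi$ with respect to $\rho$ is at most $\phi(y_k)+\eta$ on $(k-1,k)$, and we sum over $k$.

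Let now $g\in C_c^\ii(B(0,1))$ be real and radial with $\int g^2=1$, and set $g_\eps=\eps^{-1}g(\cdot/\eps)$ with $\eps=r/4$. Following~\cite{Lew}, we use the normalized orbitals
$$\phi_z=\frac{\sqrt\rho\;g_\eps(\cdot-z)}{\sqrt{\rho\ast g_\eps^2(z)}}$$
and we average the states $\bigvee_k\phi_{z_k}$ with respect to $\prod_kg_\eps(z_k-y_k)^2\,d\bP(Y)\,dZ$. Lemma~\ref{lem:gauge} applies because the disks $B(z_k,\eps)$ are disjoint. The laws of the $z_k$ add up to $\rho\ast g_\eps^2$, which cancels the normalization. The density of the mixture is therefore $\int\rho\,g_\eps(\cdot-z)^2dz=\rho$, and its energy is
\[\iint\big|\nabla_x\big(\sqrt{\rho(x)}\,g_\eps(x-z)\big)\big|^2dx\,dz=\int|\nabla\sqrt\rho|^2+\frac N{\eps^2}\int|\nabla g|^2.\qedhere\]
\end{proof}

From now on $\alpha$ belongs to a compact set $I\subset\R\setminus2\Z$, unless stated otherwise. The positive constants $c,C,C_0,C_1$ depend only on $I$.

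\section{Local exclusion and a Hardy inequality}

To control the last term in~\eqref{eq:IMS} we need to know that anyons stay apart. Let $d_j=\min_{k\neq j}|x_j-x_k|$.

\begin{lemma}[Anyons repel each other]\label{lem:Hardy}
For every square $S\subset\Omega$ and every $\Psi\in\cQ_N(\Omega)$,
\begin{equation}
q_\alpha(\Psi;S)\geq\frac c{|S|}\av{n_S(n_S-1)}_\Psi.
\label{eq:exclusion}
\end{equation}
For every $N\geq2$ and every $\Psi\in\cQ_N(\R^2)$,
\begin{equation}
\Big\langle\sum_j\frac1{d_j^2}\Big\rangle_\Psi\leq C\,q_\alpha(\Psi),\qquad\Big\langle\sum_{j\neq k}\frac1{|x_j-x_k|^2}\Big\rangle_\Psi\leq C\log N\;q_\alpha(\Psi).
\label{eq:Hardy}
\end{equation}
\end{lemma}

The exclusion bound~\eqref{eq:exclusion} is due to Lundholm and Seiringer~\cite{LunSei}, from whom we also borrow the reduction to two, three and four particles. The first inequality in~\eqref{eq:Hardy} is known for fermions~\cite{LieYau}, and the dyadic counting below is in the spirit of~\cite{Fef}. The many-anyon Hardy inequality of~\cite{LunSol13} has a factor $N$ in place of $\log N$, and it degenerates when $\alpha$ has an even numerator.

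\begin{proof}
Let $n\in\{2,3,4\}$, and let $R_n$ be the open set of configurations of $n$ points in the unit square which do not all lie in the same closed quarter. It is connected. Indeed, two points in different quarters can be brought to any two different quarters by moving one of them at a time, and meanwhile the other points move freely. It remains connected after removing the collisions, which have codimension two. We claim that
\begin{equation}
\sum_{j=1}^n\int_{R_n}|D_j^\alpha\Phi|^2\geq c\int_{R_n}|\Phi|^2\qquad\text{for all symmetric $\Phi$.}
\label{eq:Poincare}
\end{equation}
If not, there are $\alpha_k\to\alpha\in I$ and $\Phi_k$, normalized on $R_n$, whose energies tend to zero. Up to a null set, $R_n$ is a finite union of products of quarters. By the diamagnetic inequality $|\Phi_k|$ is bounded in $H^1$ on each of them, hence it is precompact in $L^2(R_n)$. In addition, $\Phi_k$ is bounded in $H^1_{\rm loc}$ away from the collisions. A subsequence thus converges in $L^2(R_n)$ to a normalized symmetric $\Phi$ with $D_j^\alpha\Phi=0$ for all $j$.

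Locally, $\Phi$ is then a multiple of $\prod_{j<k}e^{-i\alpha\arg(x_j-x_k)}$, and by connectedness it does not vanish. Place $x_1$ and $x_2$ at opposite points of a small circle around the center of the square, with the other points outside of this circle. Rotating the pair by the angle $\pi$ keeps us in $R_n$ and multiplies $\Phi$ by $e^{-i\pi\alpha}\neq1$. This contradicts the symmetry and proves~\eqref{eq:Poincare}.

Call a dyadic subsquare $Q$ of $S$ \emph{active} if it contains two, three or four particles which are not all in the same quarter of $Q$. We freeze the particles outside of $Q$ as in Lemma~\ref{lem:gauge}. After scaling, \eqref{eq:Poincare} shows that the energy of the particles in $Q$, integrated over the configurations where $Q$ is active, is at least $c|Q|^{-1}\av{\mathbf 1_{Q\text{ active}}}_\Psi$. The number of particles decreases strictly along a nested chain of active squares, so each particle lies in at most three of them. Summing over $Q$ gives
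$$3\,q_\alpha(\Psi;S)\geq c\,\Big\langle\sum_{Q\text{ active}}|Q|^{-1}\Big\rangle_\Psi.$$

When $n_S\geq2$ and $x_j\in S$, let $Q_j$ be the smallest dyadic square which contains $x_j$ and another particle. A given square is equal to $Q_j$ for at most four indices $j$. Every dyadic square with at least two particles contains a minimal such square, and the latter is active. Summing the geometric series over its ancestors, we find $\sum_j|Q_j|^{-1}\leq\frac{16}3\sum_{Q\text{ active}}|Q|^{-1}$. Therefore
\begin{equation}
q_\alpha(\Psi;S)\geq c\,\Big\langle\mathbf 1_{n_S\geq2}\sum_{x_j\in S}|Q_j|^{-1}\Big\rangle_\Psi.
\label{eq:dyadic}
\end{equation}
The quarters of the $Q_j$ which contain the $x_j$ are disjoint, so that $\sum_j|Q_j|\leq4|S|$. The Cauchy-Schwarz inequality now gives~\eqref{eq:exclusion}.

Next we sum~\eqref{eq:dyadic} over a tiling of the plane by squares of side $L$, translated uniformly at random. If $4d_j\leq L$, there is a dyadic length $s=2^{-k}L$ in $[4d_j,8d_j)$. With probability at least $9/16$, the point $x_j$ and its nearest neighbor lie in the same square of side $s$, and then $|Q_j|\leq64d_j^2$. Letting $L\to\ii$ proves the first inequality in~\eqref{eq:Hardy}.

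Finally, fix $j$ and consider $x_j$ together with the points $x_k$ for which $d_k\geq d_j$. Their mutual distances are at least $d_j$. By comparing areas, the $m$-th closest to $x_j$ is at a distance at least $\sqrt m\,d_j/3$. Hence
$$\sum_{j\neq k}\frac1{|x_j-x_k|^2}\leq18\sum_j\frac1{d_j^2}\sum_{m=1}^{N-1}\frac1m,$$
which gives the second inequality.
\end{proof}

\section{Thermodynamic limit of the ideal anyon gas}\label{sec:limit}

We now construct a wall which no particle crosses. Fix $\ell>0$ and finitely many centers $p_i\in\R^2$. For $t\in(\ell,2\ell)$, let $\phi_i(t;X)$ be the distance from $t$ to the finite set
$$\{\ell,\,2\ell,\,|x_1-p_i|,\dots,|x_N-p_i|\}.$$
As in~\cite{BinPas,Lew}, we divide by the total weight and define, for $\mathbf t=(t_i)$,
\begin{equation}
\chi_{\mathbf t}(X)=\prod_i\chi_i(t_i;X),\qquad\chi_i(t;X)=\frac{\phi_i(t;X)}{\big(\int_\ell^{2\ell}\phi_i(s;X)^2ds\big)^{1/2}}.
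\label{eq:wall}
\end{equation}
Then $\int\chi_{\mathbf t}^2\,d\mathbf t=1$, and $\chi_{\mathbf t}$ vanishes as soon as a particle is on one of the circles $\partial B(p_i,t_i)$. In the mixed state~\eqref{eq:mixed}, the radii are thus drawn at random in the gaps between the particles.

\begin{lemma}[Estimate on the wall]\label{lem:wall}
The function $\chi_{\mathbf t}$ is bounded, symmetric and Lipschitz. With $m_i=n_{B(p_i,2\ell)}(X)$, we have almost everywhere
$$\sum_{j=1}^N\int|\nabla_j\chi_{\mathbf t}|^2d\mathbf t\leq\frac{12}{\ell^2}\sum_i(m_i+1)^2.$$
\end{lemma}

\begin{proof}
The particles cut $(\ell,2\ell)$ into at most $m_i+1$ intervals, and one of length $a$ contributes $a^3/12$ to $\int\phi_i^2dt$. By convexity,
$$\int_\ell^{2\ell}\phi_i^2\,dt\geq\frac{\ell^3}{12(m_i+1)^2}\geq\frac{\ell^3}{12(N+1)^2}.$$
Since $\phi_i$ is bounded and $1$-Lipschitz in $X$, the first assertion follows. In $L^2(dt)$, the derivative $\nabla_X\chi_i$ is the component of $\nabla_X\phi_i/\|\phi_i\|$ orthogonal to $\chi_i$. Hence $\int|\nabla_X\chi_i|^2dt\leq\ell/\|\phi_i\|^2\leq12(m_i+1)^2/\ell^2$. The cross terms between different $i$ vanish by the same orthogonality.
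\end{proof}

\begin{theorem}[Thermodynamic limit]\label{thm:limit}
Let $e(\alpha)=\inf_{n\geq1}E_n^\Dir/n^2$. Then $c\leq e(\alpha)\leq2\pi^2$ and, for all $N\geq1$,
\begin{align}
0&\leq E_N^\Dir-E_N^\Neu\leq CN^{3/2},\label{eq:DN}\\
0&\leq E_N^\Dir-e(\alpha)N^2\leq CN^{7/4}.\label{eq:rate}
\end{align}
In particular,
$$\lim_{N\to\ii}\frac{E_N^\Dir}{N^2}=\lim_{N\to\ii}\frac{E_N^\Neu}{N^2}=e(\alpha).$$
\end{theorem}

By scaling, $e(\alpha)\rho^2$ is the energy per unit area of the gas at density $\rho$. We have $e(1)=2\pi$, and the two-term Weyl formula for the square shows that the power $3/2$ in~\eqref{eq:DN} cannot be lowered at $\alpha=1$. We do not expect the power $7/4$ to be optimal. For $\alpha\in2\Z$ both limits are trivially $e(\alpha)=0$.

\begin{proof}
We write $E_n=E_n^\Dir$ and $e=e(\alpha)$. The bounds on $e$ follow from $E_1=2\pi^2$ and~\eqref{eq:exclusion}. Let $M=\lceil\sqrt N\rceil$ and $\ell=1/M$, so that $N\leq\ell^{-2}\leq4N$. We divide the unit square into $M^2$ \emph{tiles} of side $\ell$.

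\smallskip
\emph{Step 1. Two upper bounds.} Putting each particle in its own tile gives $E_n\leq8\pi^2nN$ for $n\leq N$. We claim that
\begin{equation}
E_N\leq E_n+C_0N(N-n)+C_0N^{3/2},\qquad0\leq n\leq N.
\label{eq:add}
\end{equation}
This is clear if $N-n\geq N/4$ or $M<4$. Otherwise, put $N-n$ particles in distinct tiles of the last $\lceil(N-n)/M\rceil$ rows. These rows have the width $w\leq(N-n)/N+\ell\leq1/2$. Put the other $n$ particles in a square of side $1-w$. Lemma~\ref{lem:gauge} gives $E_N\leq(1-w)^{-2}E_n+8\pi^2N(N-n)$, and~\eqref{eq:add} follows.

Next, let $1\leq n\leq N$ and write $N=an+b$ with $0\leq b<n$. Dividing the square into $J^2$ equal squares with $J=\lceil\sqrt{a+1}\rceil$, we obtain $E_N\leq J^2(aE_n+E_b)$. Since $J^2\leq(N/n)(1+C\sqrt{n/N})$, this yields
\begin{equation}
\frac{E_N}{N^2}\leq\frac{E_n}{n^2}+C\sqrt{\frac nN}.
\label{eq:subadd}
\end{equation}
In particular $E_N/N^2\to e$.

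\smallskip
\emph{Step 2. Inserting a wall.} To prove~\eqref{eq:DN} we may assume that $M\geq8$. Let $\Psi\in\cQ_N((0,1)^2)$ be normalized, with $\Delta:=E_N-q_\alpha(\Psi)>0$. We have to show that $\Delta\leq CN^{3/2}$. Consider the frames and their energies
$$F_k=(0,1)^2\setminus(k\ell,1-k\ell)^2,\qquad u_k=q_\alpha(\Psi;F_k).$$
We have $u_0=0$ and $u_k\leq8\pi^2N^2$. Each layer $F_{k+1}\setminus F_k$ consists of at most $4M$ tiles.

Fix an integer $0\leq k\leq M/2-4$ and let $S=[(k+2)\ell,1-(k+2)\ell]^2$. We use~\eqref{eq:wall}, taking for the $p_i$ the points of $\ell\Z^2$ on $\partial S$, and we set
$$\omega_{\mathbf t}=S\cup\bigcup_iB(p_i,t_i).$$
The disks cover $\partial S$, so $\omega_{\mathbf t}$ is open and its boundary is contained in the circles. It lies in $(k\ell,1-k\ell)^2$. It is also simply connected: moving a point straight towards its projection on the convex set $S$ does not increase its distance to any $p_i$, and this retracts $\omega_{\mathbf t}$ onto $S$.

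Each disk $B(p_i,2\ell)$ is covered by $16$ tiles of $F_{k+4}\setminus F_k$, and each tile is used at most $16$ times. Lemma~\ref{lem:wall} and~\eqref{eq:exclusion} therefore bound the cost of the wall by
\begin{align*}
\mathcal I:=\Big\langle\sum_j\int|\nabla_j\chi_{\mathbf t}|^2d\mathbf t\Big\rangle_\Psi
&\leq\frac C{\ell^2}\sum_{T\subset F_{k+4}\setminus F_k}\av{n_T(n_T-1)+1}_\Psi\\
&\leq C(u_{k+4}-u_k)+CN^{3/2},
\end{align*}
where the sum is over tiles. On the other hand, \eqref{eq:IMS} and Lemma~\ref{lem:gauge}~$(ii)$ give
\begin{align*}
q_\alpha(\Psi)+\mathcal I
&\geq\int q_\alpha(\chi_{\mathbf t}\Psi;F_k)\,d\mathbf t+\int q_\alpha(\chi_{\mathbf t}\Psi;\omega_{\mathbf t})\,d\mathbf t\\
&\geq u_k+\int\av{E_{n_{\omega_{\mathbf t}}}}_{\chi_{\mathbf t}\Psi}\,d\mathbf t\\
&\geq u_k+E_N-C_0N\av{n_{F_{k+2}}}_\Psi-C_0N^{3/2}.
\end{align*}
In the second line we used that $E_n^\Dir(\omega_{\mathbf t})\geq E_n$. In the third we used~\eqref{eq:add}, the bound $N-n_{\omega_{\mathbf t}}\leq n_{F_{k+2}}$, and the fact that the mixed state has the same $N$-particle density as $\Psi$.

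With $c$ the constant in~\eqref{eq:exclusion}, we have $C_0Nn_T\leq\frac c2\ell^{-2}n_T(n_T-1)+CN$ for every tile. Summing over the tiles of $F_{k+2}$ gives
$$C_0N\av{n_{F_{k+2}}}_\Psi\leq\tfrac12u_{k+2}+C(k+1)N^{3/2}.$$
Since $u_{k+2}\leq u_{k+4}$, we have shown that
\begin{equation}
\Delta\leq C_1(u_{k+4}-u_k)-\tfrac12u_k+C_1(k+1)N^{3/2}.
\label{eq:recursion}
\end{equation}

\smallskip
\emph{Step 3. Averaging over the position of the wall.} Let $\theta=C_1/(C_1+1/2)<1$ and $J=\lfloor M/8\rfloor-1$. We multiply~\eqref{eq:recursion} at $k=4s$ by $\theta^s$ and sum over $0\leq s\leq J$. The terms $C_1\theta^s(u_{4s+4}-\theta^{-1}u_{4s})$ telescope, and we find
$$\Delta\leq C_1\theta^Ju_{4J+4}+C_1N^{3/2}\sum_{s\geq0}(4s+1)\theta^s\leq CN^{3/2},$$
because $\theta^JN^2$ is bounded. This proves~\eqref{eq:DN}.

\smallskip
\emph{Step 4. The rate.} Fix $m\geq1$. Take a state of $L^2m$ particles whose energy is within $1$ of $E_{L^2m}$, and divide the square into $L^2$ equal squares. Let $\nu$ be the law of the number of particles in a uniformly chosen square, which has mean $m$. By Lemma~\ref{lem:gauge}~$(ii)$ and Step 1, we have for $L$ large enough
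$$\sum_n\nu(n)E_n^\Neu\leq L^{-4}(E_{L^2m}+1)\leq em^2+1.$$
Inserting~\eqref{eq:DN} and $\sum_n\nu(n)n^2=m^2+\sum_n\nu(n)(n-m)^2$, we see that at least one $n$ satisfies
$$e(n-m)^2+(E_n-en^2)\leq Cn^{3/2}+1.$$
Both terms on the left are non-negative and $e\geq c$. For large $m$ this forces $m/2\leq n\leq2m$ and $E_n/n^2\leq e+Cm^{-1/2}$. We choose $m=\lfloor\sqrt N\rfloor$ and obtain~\eqref{eq:rate} from~\eqref{eq:subadd}.
\end{proof}

\section{Continuity in the statistics parameter}\label{sec:continuity}

Changing $\alpha$ into $\alpha+\delta$ adds a magnetic field proportional to the number of particles, which is not a small perturbation in a large system. We compensate it with flux quanta, which are pure gauge, placed at random around the particles.

\begin{theorem}[Continuity]\label{thm:continuity}
For all $\alpha\in I$, $\delta\in\R$ and $N\geq2$, we have
\begin{equation}
E_N^\Dir(\alpha+\delta)\leq\big(1+C|\delta|\log N\big)E_N^\Dir(\alpha).
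\label{eq:shift}
\end{equation}
The function $e$ is continuous on $\R$ and, for $\alpha,\beta\in I$ with $0<|\alpha-\beta|\leq1/2$,
\begin{equation}
|e(\alpha)-e(\beta)|\leq C|\alpha-\beta|\log\frac1{|\alpha-\beta|}.
\label{eq:loglip}
\end{equation}
\end{theorem}

The energy of the gas thus has no jumps at rational values of $\alpha$, although cusps are not excluded. Near the fermionic point we obtain $e(1+\delta)=2\pi+O(|\delta\log|\delta||)$, with the thermodynamic limit taken first.

\begin{proof}
Let $g\geq0$ be smooth and radial, with support in $\{1/4<|z|<1/2\}$ and $\int g^2=1$. As in Onsager's smearing argument~\cite{Ons}, we spread each particle over a distance comparable to that of its nearest neighbor:
$$h_X(z)=\sum_{k=1}^N\frac1{d_k}\,g\Big(\frac{z-x_k}{d_k}\Big).$$
The terms lie in the disjoint disks $B(x_k,d_k/2)$, so $\int h_X^2=N$. Newton's theorem gives
\begin{equation}
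\int K(x_j-z)\,h_X(z)^2\,dz=A_j,
\label{eq:Newton}
\end{equation}
since the annulus around $x_j$ does not contribute. Each $d_k$ is $\sqrt2$-Lipschitz in $X$, and $|x_j-z|\geq|x_j-x_k|/2$ on the $k$-th annulus for $k\neq j$. Hence
\begin{equation}
\int|\nabla_Xh_X|^2dz\leq C\sum_k\frac1{d_k^2},\qquad\int\frac{h_X(z)^2}{|x_j-z|^2}\,dz\leq C\sum_{k\neq j}\frac1{|x_j-x_k|^2}.
\label{eq:h}
\end{equation}

Write $\delta=\sigma\lambda$ with $\sigma=\pm1$ and $\lambda>0$. Our auxiliary variable is a finite sequence $Z=(z_1,\dots,z_m)$ of points of the plane, and $\int dZ$ includes the sum over $m\geq0$. We define
$$\chi_Z(X)=\Big(\frac{e^{-\lambda N}\lambda^m}{m!}\Big)^{1/2}\prod_{l=1}^mh_X(z_l),\qquad U_Z(X)=\prod_{l=1}^m\prod_{j=1}^Ne^{-i\sigma\arg(x_j-z_l)}.$$
For fixed $X$, $\chi_Z^2\,dZ$ is the law of the Poisson process of intensity $\lambda h_X^2$. The phase $U_Z$ is single-valued and symmetric, and $\chi_Z$ vanishes near its singularities because $h_X=0$ on $B(x_j,d_j/4)$. For $\Psi\in\cQ_N((0,1)^2)$ normalized with compact support, the function $\Psi_Z=U_Z\chi_Z\Psi$ is therefore symmetric, compactly supported and $H^1_{\rm loc}$ away from the collisions. Moreover $\int\|\Psi_Z\|^2dZ=1$, and
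$$U_Z^{-1}D_j^{\alpha+\delta}\Psi_Z=\chi_ZD_j^\alpha\Psi-i(\nabla_j\chi_Z)\Psi+\chi_ZW_j\Psi,$$
where $W_j=\delta A_j-\sigma\sum_lK(x_j-z_l)$.

By~\eqref{eq:Newton} and the formulas for the mean and the variance of a Poisson sum,
$$\int W_j\,\chi_Z^2\,dZ=0,\qquad\int|W_j|^2\chi_Z^2\,dZ=\lambda\int\frac{h_X(z)^2}{|x_j-z|^2}\,dz.$$
Since $\int h_X\nabla_Xh_X\,dz=0$, we also have
$$\int\chi_Z\nabla_X\chi_Z\,dZ=0,\qquad\int|\nabla_X\chi_Z|^2dZ=\lambda\int|\nabla_Xh_X|^2dz.$$
When we expand the square, the two cross terms involving $D_j^\alpha\Psi$ vanish after integration over $Z$. The third one is purely imaginary and drops out. With~\eqref{eq:h} and~\eqref{eq:Hardy} we arrive at
\begin{align*}
\int q_{\alpha+\delta}(\Psi_Z)\,dZ&\leq q_\alpha(\Psi)+C\lambda\Big\langle\sum_{j\neq k}\frac1{|x_j-x_k|^2}\Big\rangle_\Psi\\
&\leq(1+C\lambda\log N)\,q_\alpha(\Psi).
\end{align*}
The left side is at least $E_N^\Dir(\alpha+\delta)$, which proves~\eqref{eq:shift}.

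The definition of $e$, together with~\eqref{eq:shift} and~\eqref{eq:rate}, gives
$$e(\alpha+\delta)\leq(1+C|\delta|\log N)\big(e(\alpha)+CN^{-1/4}\big).$$
We take $\delta=\beta-\alpha$ and $N=\lceil|\delta|^{-4}\rceil$. Exchanging $\alpha$ and $\beta$ then gives~\eqref{eq:loglip}.

By periodicity it remains to prove the continuity at $0$. The collisions have zero capacity, so for every $n$ there is a normalized, smooth and symmetric $\Phi$, compactly supported away from them, with $q_0(\Phi)\leq2\pi^2n+1$. Then $0\leq e(\alpha)\leq q_\alpha(\Phi)/n^2$ and $q_\alpha(\Phi)\to q_0(\Phi)$ when $\alpha\to0$. We conclude by letting $n\to\ii$.
\end{proof}

\section{Thomas-Fermi limit of the Levy-Lieb functional}

We finally turn to inhomogeneous systems. Given a continuous potential $V\geq0$ which tends to infinity at infinity, let $E_N^V$ be the infimum of
$$q_\alpha(\Psi)+N\int_{\R^2}V\rho_\Psi$$
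over normalized $\Psi\in\cQ_N(\R^2)$.

\begin{theorem}[Thomas-Fermi limit]\label{thm:TF}
Let $\alpha\notin2\Z$.

$(i)$ Let $\rho$ be a continuous probability density which tends to zero at infinity, with $\sqrt\rho\in H^1(\R^2)$. Then
$$\lim_{N\to\ii}\frac{T_\alpha(N\rho)}{N^2}=e(\alpha)\int_{\R^2}\rho^2.$$

$(ii)$ We have
$$\lim_{N\to\ii}\frac{E_N^V}{N^2}=\min_{\rho\geq0,\ \int\rho=1}\int_{\R^2}\big(e(\alpha)\rho^2+V\rho\big).$$
If $\Psi_N$ has the energy $E_N^V+o(N^2)$, then $\rho_{\Psi_N}/N$ converges narrowly to the unique minimizer $\rho_{\rm TF}=(\mu-V)_+/(2e(\alpha))$, where $\mu$ is fixed by $\int\rho_{\rm TF}=1$.
\end{theorem}

Part $(i)$ is the local density approximation for anyons, with the particle number and the density both fixed exactly. For electrons in the grand canonical ensemble, this approximation was justified in~\cite{LewLieSei}. By scaling, part $(ii)$ shows that the ground state energy of $\sum_j\big((D_j^\alpha)^2+|x_j|^2\big)$ is asymptotic to
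$$\frac43\sqrt{\frac{e(\alpha)}\pi}\;N^{3/2}.$$
This is the law predicted in~\cite{ChiSen,LiBhaMur}, with $e(\alpha)$ in place of its mean-field approximation.

\begin{proof}
We write again $e=e(\alpha)$.

\smallskip
\emph{Step 1. Lower bound.} By Theorem~\ref{thm:limit}, $E_n^\Neu\geq en^2-Cn^{3/2}$ for all $n\geq0$. Tile the plane with squares $Q$ of side $h$. Lemma~\ref{lem:gauge}~$(ii)$, Jensen's inequality and $\sum_Qn_Q^{3/2}\leq N^{3/2}$ show that every normalized $\Psi$ satisfies
$$q_\alpha(\Psi)\geq\frac e{h^2}\sum_Q\Big(\int_Q\rho_\Psi\Big)^2-\frac{CN^{3/2}}{h^2}.$$
We average over the translations of the tiling. With $b_h=h^{-2}\mathbf 1_{[0,h]^2}$ this gives
\begin{equation}
q_\alpha(\Psi)\geq e\,\|\rho_\Psi\ast b_h\|_{L^2}^2-\frac{CN^{3/2}}{h^2}.
\label{eq:lower}
\end{equation}
By convexity the same holds for mixed states. Letting $N\to\ii$ and then $h\to0$ proves the lower bound in $(i)$.

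\smallskip
\emph{Step 2. A trial state.} Let $\sigma$ be a continuous probability density with compact support. In the same tiling, choose integers $n_Q$ with $\sum_Qn_Q=N$ and $n_Q/N\to\int_Q\sigma$, taking $n_Q=0$ when $\int_Q\sigma=0$. Gluing almost optimal Dirichlet states in the squares, we obtain a state $\Phi_N$ with $\int_Q\rho_{\Phi_N}=n_Q$ and
\begin{equation}
\limsup_{N\to\ii}\frac{q_\alpha(\Phi_N)}{N^2}\leq\frac e{h^2}\sum_Q\Big(\int_Q\sigma\Big)^2\leq e\int\sigma^2.
\label{eq:upper}
\end{equation}

\smallskip
\emph{Step 3. Proof of $(ii)$.} The upper bound follows from~\eqref{eq:upper} with $\sigma=\rho_{\rm TF}$ and $h\to0$, since $V$ is continuous. If $\Psi_N$ is as in the statement, then $\int V\rho_{\Psi_N}/N$ is bounded, so a subsequence of $\rho_{\Psi_N}/N$ converges narrowly to a probability $\nu$. By~\eqref{eq:lower} and lower semi-continuity, along this subsequence,
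$$\liminf\frac{E_N^V}{N^2}\geq e\|\nu\ast b_h\|_{L^2}^2+\int V\,d\nu\qquad\text{for all $h>0$.}$$
Letting $h\to0$, we find that $\nu$ has a density in $L^2$ which minimizes the Thomas-Fermi energy. By strict convexity $\nu=\rho_{\rm TF}$, and $(ii)$ follows.

\smallskip
\emph{Step 4. Restoring the density.} It remains to prove the upper bound in $(i)$. Fix $0<\eps<1/2$ and let $\sigma=(\rho-\eta)_+/\int(\rho-\eta)_+$, with $\eta>0$ so small that
$$\sigma\leq(1+\eps/4)\rho,\qquad\|\sigma-\rho\|_{L^\ii}\leq\eps.$$
The compact set $\Lambda=\{\rho\geq\eta/2\}$ is a neighborhood of the support of $\sigma$. Translate the state $\Phi_N$ of Step 2 by a random vector with a smooth and compactly supported density $\kappa$. The resulting mixed state has the same energy, and its density is $N\sigma_N$ with $\sigma_N=\kappa\ast\rho_{\Phi_N}/N$. We have $\|\nabla\sigma_N\|_{L^\ii}\leq\|\nabla\kappa\|_{L^\ii}$ and, comparing the masses in each square,
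$$\limsup_{N\to\ii}\|\sigma_N-\sigma\|_{L^\ii}\leq\|\kappa\ast\sigma-\sigma\|_{L^\ii}+3h\|\nabla\kappa\|_{L^\ii}.$$
We choose $\kappa$ concentrated near the origin, and then $h$ small. For large $N$, the function $\sigma_N$ is then supported in $\Lambda$ and satisfies
$$\sigma_N\leq(1+\eps/2)\rho,\qquad\|\sigma_N-\rho\|_{L^\ii}\leq2\eps.$$

Define $\tau_N$ by $\rho=(1-\eps)\sigma_N+\eps\tau_N$. It is a probability density with
$$\frac\rho2\leq\tau_N\leq\|\rho\|_{L^\ii}+3,\qquad\int|\nabla\sqrt{\tau_N}|^2\leq\frac1{\eps^2}\int\frac{|\nabla\rho|^2+|\nabla\sigma_N|^2}\rho.$$
The last integral is bounded uniformly in $N$, since $\sigma_N$ is supported in $\Lambda$. By Theorem~\ref{thm:apriori},
$$T_\alpha(N\tau_N)\leq CN^2\big(\|\rho\|_{L^\ii}+3\big)+O(N).$$
The convexity of $T_\alpha$ and~\eqref{eq:upper} now give
$$\limsup_{N\to\ii}\frac{T_\alpha(N\rho)}{N^2}\leq(1+\eps/4)^2\,e\int\rho^2+C\eps\big(\|\rho\|_{L^\ii}+3\big),$$
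and we let $\eps\to0$.
\end{proof}

\begin{remark}
Our arguments do not give the value of $e(\alpha)$ at any non-integer $\alpha$. We also do not know whether the logarithm in~\eqref{eq:loglip} is needed.
\end{remark}

\end{document}
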